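\documentclass[12pt,a4paper]{amsart}
\usepackage[a4paper,inner=2.8cm,outer=2.5cm,top=2.8cm,bottom=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\hypersetup{colorlinks=true,linkcolor=blue,citecolor=blue}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\Mrt}{\mathcal{M}^{\mathrm{rt}}}
\newcommand{\oM}{\overline{\mathcal{M}}}
\newcommand{\Cg}{\mathcal{C}_g}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\kk}{\kappa^{\circ}}
\newcommand{\hT}{\widehat{T}}
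\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title[The socle pairing via PPZ relations]{The socle pairing on $\mathcal{M}^{\mathrm{rt}}_{g,n}$ and the even $\kappa$-classes via Pandharipande-Pixton-Zvonkine relations}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that Faber's pairing between the tautological Chow groups $R^e$ and $R^{g-2+n-e}$ of the moduli space of $n$-pointed genus $g$ curves with rational tails is perfect for all $n$ and all $e\leq g/3-2$. The same holds for the fibre powers of the universal curve. We also determine the relations among the even $\kappa$-classes on $\M_{g,n}$, $n\geq 1$, in every genus and degree: there are none up to degree $2g/3$, and above this degree they are all $3$-spin relations. The proofs express the solutions of the $3$-spin relations as residues, and use an extension of Faber's socle evaluation to negative powers of the cotangent classes.
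\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Mumford~\cite{Mum83} introduced the tautological ring $R^*(\M_g)$ as the subring of the rational Chow ring generated by the $\kappa$-classes. There are three natural ways to add $n$ marked points while keeping a smooth curve of genus $g\geq 2$. On $\M_{g,n}$ the points are distinct, and the tautological ring is generated by $\psi$- and $\kappa$-classes. On the fibre power $\Cg^n$ of the universal curve they may collide, and the diagonals are further generators. On the space $\Mrt_{g,n}$ of curves with rational tails the diagonals are replaced by boundary divisors.

The top of these rings is well understood. On $\Cg^n$ and $\Mrt_{g,n}$ the last non-zero group has degree $g-2+n$ and dimension one~\cite{Loo95,Fab99,GV05}. On $\M_{g,n}$, $n\geq1$, it has degree $g-1$ and dimension $n$~\cite{Loo95,Ion02,BSZ16}. Kramer, Labib, Lewanski, and Shadrin~\cite{KLLS} derived the vanishing and the upper bound on $\M_{g,n}$ from the $r$-spin relations of Pandharipande, Pixton, and Zvonkine~\cite{PPZ19}, and obtained upper bounds in the lower degrees as well.

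Two conjectures have guided the study of the lower degrees. The first is Faber's conjecture that the product into the top degree is a perfect pairing, see~\cite{Fab99} for $\M_g$, \cite{Pan02} for $\Mrt_{g,n}$, and~\cite{BSZ16} for a version on $\M_{g,n}$. The second says that the $3$-spin relations~\cite{Pix12,PPZ15}, which on $\M_g$ are the Faber-Zagier relations~\cite{PP13}, are complete. The rings have been computed in low genus~\cite{Fab99,Tav14,PTY21}, but neither conjecture is true in full generality. Pixton~\cite{Pix26} has shown that Faber's pairing is degenerate on $\M_{25}$, following counterexamples on other moduli spaces, for which see~\cite{CLS26}. Relations beyond the $3$-spin ones have been found on spaces of stable curves~\cite{OAI26,CKPPPS26}. The question is now in which degrees, and for which classes, the two conjectures hold.

In this paper we prove that the pairing
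\[
R^e(X)\times R^{g-2+n-e}(X)\longrightarrow \Q,\qquad X=\Cg^n\ \text{ or }\ X=\Mrt_{g,n},
\]
is perfect for all $e\leq g/3-2$ and all $n\geq 0$ (theorem~\ref{thm:main}). The range is linear in the genus and independent of the number of points. We also prove that, on $\M_{g,n}$ with $n\geq 1$, both conjectures hold in \emph{all} degrees for polynomials in $\kappa_2,\kappa_4,\kappa_6,\dotsc$. These classes are algebraically independent up to degree $2g/3$, which is twice the range given by homological stability, and in any degree such a polynomial vanishes exactly when it is a $3$-spin relation (theorem~\ref{thm:even} and corollary~\ref{cor:even}).

We work with the linear forms that annihilate the relations. After a Borel transform, the two hypergeometric series in the $3$-spin relations become $\sin\theta$ and $\sin 2\theta$, and the residue theorem on the line with coordinate $\cos\theta$ produces many such forms. Above degree $2g/3$ a dimension count shows that there are no others. This describes $R^{d}(\M_{g,n})$ for $d>2g/3$ (theorem~\ref{thm:open}). To pass to $\Cg^n$ we formally invert the cotangent classes. The ring then splits into one factor for each diagonal stratum, a linear form is represented factor by factor, and it remains to prove that the resulting class has no poles.

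We do not prove the Faber-Zagier conjecture. The dimension count does not reach below degree $2g/3$, and in these degrees we only treat the classes of section~\ref{sec:even}.

\subsection{Organization of the paper}

Section~\ref{sec:PPZ} states the relations and introduces the residues. Section~\ref{sec:Laurent} extends Faber's evaluation to negative exponents. In section~\ref{sec:open} we solve the relations on $\M_{g,n}$, using a linear independence statement that is proved in section~\ref{sec:nondeg}. The perfect pairing is established in section~\ref{sec:pairing}, and the even $\kappa$-classes are treated in section~\ref{sec:even}. Throughout, $g\geq 2$, the ground field is $\mathbb{C}$, and Chow groups have rational coefficients.

\section{Pandharipande-Pixton-Zvonkine relations}\label{sec:PPZ}

In this section we write the $3$-spin relations on $\M_{g,n}$ as conditions on a generating function, and define the functions from which their solutions will be built.

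\subsection{Definition}

Fix $n\geq 0$ and put $\chi=2g-2+n$. Let $S_{g,n}=\Q[\psi_1,\dots,\psi_n,\kappa_1,\kappa_2,\dots]$. This graded ring maps onto $R^*(\M_{g,n})$, where $\kappa_m$ is the Arbarello-Cornalba class. For power series $I=\sum_k I_kv^k$ and $J_i=\sum_k J_{i,k}v^k$, $i=1,\dots,n$, with $I_0$ invertible, set
\[
\Omega(I;J)=I_0^{-\chi}\exp\Big(-\sum_{m\geq 1}\kappa_m\,[v^m]\log (I/I_0)\Big)\prod_{i=1}^n J_i(\psi_i).
\]
Give $I_k$ and $J_{i,k}$ the degree $k$. Let $\mathcal F^d$ be the space of polynomials of degree $d$ in these variables and $I_0^{-1}$ that are linear in each $J_i$ and are multiplied by $\lambda^{-\chi}$ when $I$ is multiplied by $\lambda$. The map $\ell\mapsto \ell(\Omega(I;J))$ identifies the dual of $S^d_{g,n}$ with $\mathcal F^d$. We use this identification from now on.

Write $(x)_k=\Gamma(x+k)/\Gamma(x)$ and define
\[
\sA=\sum_{k\geq 0}\frac{(\frac16)_k(\frac56)_k}{k!}v^k,\qquad
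\sB=\sum_{k\geq 0}\frac{(-\frac16)_k(\frac76)_k}{k!}v^k,\qquad
\sC_{3k}=v^k\sA,\quad \sC_{3k+1}=v^k\sB .
\]
Consider the substitution
\begin{equation}\label{eq:subst}
I=\sA+\sum_{j>0}c_j\sC_j,\qquad J_i=\sum_{j\geq 0}c_{i,j}\sC_j,
\end{equation}
where $j\not\equiv 2 \pmod 3$. The \emph{charge} of a monomial in the variables $c_j$, $c_{i,j}$ is the sum of the indices $j$ of its factors.

\begin{theorem}[\cite{PPZ15,Jan17}]\label{thm:PPZ}
After the substitution~\eqref{eq:subst}, the coefficient in $\Omega(I;J)$ of any monomial whose charge is one of the numbers
\begin{equation}\label{eq:charges}
3d-g-1,\quad 3d-g-3,\quad 3d-g-5,\quad\dots
\end{equation}
has vanishing component in $R^d(\M_{g,n})$.
\end{theorem}

Up to non-zero scalars, these are the restrictions to $\M_{g,n}$ of the relations of~\cite{Pix12}. We call their linear combinations the \emph{$3$-spin relations}. We say that a function $F(I;J)$ is \emph{$d$-admissible} if, after the substitution~\eqref{eq:subst}, it contains no monomial with charge in the list~\eqref{eq:charges}. The $d$-admissible elements of $\mathcal F^d$ are thus the linear forms on $S^d_{g,n}$ that annihilate the $3$-spin relations.

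\subsection{Analysis of relations}

For $m\in\Z$ define the Borel transform
\[
I^{[m]}(\xi)=\sum_{k\geq 0}\frac{I_k\,\xi^{k+m+1/2}}{(\frac32)_{k+m}} .
\]
The derivative of $I^{[m]}$ is $I^{[m-1]}$, and $(vI)^{[m]}=I^{[m+1]}$. The same formula defines the transform of a Laurent series. Near $\xi=0$ we also use the coordinates $\theta$ and $y=\cos\theta$ given by
\[
\xi=\sin^2\tfrac{3\theta}{2}=\tfrac12(1-y)(2y+1)^2,\qquad \xi_y\coloneqq\frac{d\xi}{dy}=-\tfrac32(2y+1)(2y-1).
\]
Here $\xi=0$ corresponds to $\theta=0$ and $y=1$. A polynomial in $y$ has \emph{type $N$} if it is a linear combination of the $y^i$ with $0\leq i\leq N$ and $i\equiv N \pmod 2$. We list the admissible indices $j$ in increasing order as $j(m)=\lfloor 3m/2\rfloor$, $m\geq 0$.

\begin{lemma}\label{lem:trig}
\begin{enumerate}
\item We have $\sA^{[0]}=\frac32\sin\theta$. For $m\geq 0$, the quotient $\sC_j^{[m]}/\sin\theta$ is a polynomial of type $j+3m$.
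\item The series $\sC_{j(0)},\dots,\sC_{j(m)}$ are linearly independent modulo $v^{m+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The classical identity
\[
\sin(2\nu\arcsin\sqrt\xi)=2\nu\sqrt\xi\;{}_2F_1\big(\tfrac12-\nu,\tfrac12+\nu;\tfrac32;\xi\big)
\]
at $\nu=\frac13$ and $\nu=\frac23$ gives $\sA^{[0]}=\frac32\sin\theta$ and $\sB^{[0]}=\frac34\sin2\theta$. For $k$ prime to $3$ we have
\[
\int_0^\xi\sin k\theta\,d\xi=\frac34\Big(\frac{\sin (k-3)\theta}{k-3}-\frac{\sin(k+3)\theta}{k+3}\Big).
\]
By induction, $\sC_j^{[0]}$ is a linear combination of the $\sin k\theta$ with $k$ prime to $3$, $1\leq k\leq j+1$, and $k\equiv j+1\pmod 2$, in which $\sin(j+1)\theta$ occurs. Since $\sin k\theta/\sin\theta$ has type $k-1$ and $\sC_j^{[m]}=\sC_{j+3m}^{[0]}$, the first statement follows.

The transforms of $\sC_{j(0)},\dots,\sC_{j(m)}$ span the same space as $m+1$ distinct functions $\sin k\theta$. By the Vandermonde determinant, no non-zero element of this space is $O(\theta^{2m+3})$. This is the second statement.
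\end{proof}

\subsection{Words and their residues}

Put $w_m=I^{[m]}$ and $w_{i,m}=J_i^{[m]}$. A \emph{word} is a monomial
\begin{equation}\label{eq:word}
\mu=w_0^{-\chi-k}\prod_{i=1}^n w_{i,a_i}\prod_{j=1}^k w_{b_j},\qquad k\geq 0,\quad a_i\in\Z,\quad b_j\in\Z\setminus\{0\}.
\end{equation}
It is \emph{reduced} if no $b_j$ equals $-1$. Its \emph{weight} and its \emph{size} are
\[
|\mu|=\sum a_i+\sum b_j,\qquad \|\mu\|=\sum|a_i|+\sum|b_j| .
\]
The number $q(\mu)=(\|\mu\|-|\mu|)/2$ counts the derivatives in $\mu$.

The product $\bar\mu=\xi^{g-1-|\mu|}\mu$ is a power series in $\xi$, and $[\xi^d]\bar\mu\in\mathcal F^d$. In particular, the residue $\Res\mu\,d\xi$ at $\xi=0$ is the element $[\xi^d]\bar\mu$ with $d=g-2-|\mu|$.

\begin{proposition}\label{prop:nondeg}
Let $n\geq 0$ and $s\geq 0$.
\begin{enumerate}
\item For every $d$, the span of the $[\xi^d]\bar\mu$ over all words of size at most $s$ is equal to their span over the reduced words of size at most $s$.
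\item If $d\geq 2s$, the elements $[\xi^d]\bar\mu$, for $\mu$ reduced and of size at most $s$, are linearly independent.
\end{enumerate}
\end{proposition}

The proof is given in section~\ref{sec:nondeg}.

\section{Faber's evaluation with negative exponents}\label{sec:Laurent}

In this section we interpret the residues of words as intersection numbers on $\Cg^n$. Words with negative indices correspond to formal classes with poles.

\subsection{The formal tautological ring}

Write $\kk_m$ for the $\kappa$-classes pulled back from $\M_g$, with $\kk_0=2g-2$ and $\kk_{-1}=0$. The ring $R^*(\Cg^n)$ is generated by these classes, the cotangent classes $K_i$, and the diagonals $\Delta_{ij}$. They satisfy
\begin{equation}\label{eq:diagonal}
\Delta_{ij}K_i=\Delta_{ij}K_j,\qquad \Delta_{ij}\Delta_{jk}=\Delta_{ij}\Delta_{ik},\qquad \Delta_{ij}^2=-\Delta_{ij}K_i .
\end{equation}
On the complement $\M_{g,n}$ of the diagonals we have
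\begin{equation}\label{eq:AC}
\psi_i=K_i,\qquad \kappa_m=\kk_m+\sum_{i=1}^nK_i^m .
\end{equation}

Adjoin new variables $\kk_m$ of degree $m$ for $m\leq -2$, and let
\[
L_n=\Q[K_1^{\pm1},\dots,K_n^{\pm1}][\kk_m\mid m\neq 0,-1].
\]
We define $\psi_i$ and $\kappa_m\in L_n$, for all $m\in\Z$, by~\eqref{eq:AC}. Then $S_{g,n}\subset L_n$ is the subring of polynomials in the $K_i$ and the $\kk_m$ with $m>0$. The \emph{size} of a monomial $\prod K_i^{a_i}\prod\kk_{b_j}$ is $\sum|a_i|+\sum|b_j|$. An element has size at most $s$ if all its monomials do.

For a set partition $\sigma$ of $\{1,\dots,n\}$, let $L_\sigma$ be a copy of $L_{|\sigma|}$ with one variable $K_B$ for each block $B$. Put
\[
\hT_n=\prod_\sigma L_\sigma ,
\]
and write $\beta_\sigma$ for the components of $\beta\in\hT_n$. We define elements $\kk_m$, $K_i$, $\Delta_{ij}$ of $\hT_n$ as follows. If $B$ is the block of $\sigma$ that contains $i$, their components in $L_\sigma$ are $\kk_m$, $K_B$, and
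\[
(\Delta_{ij})_\sigma=\begin{cases}-K_B&\text{if }j\in B,\\ 0&\text{otherwise.}\end{cases}
\]
These elements satisfy~\eqref{eq:diagonal}. In this way $\hT_n$ is an $L_n$-algebra.

Let $\Delta_\tau$ be the product of the $\Delta_{ij}$ along a spanning tree of each block of $\tau$. Its component in $L_\sigma$ vanishes unless $\tau$ refines $\sigma$, and its component in $L_\tau$ is the unit $\pm\prod_B K_B^{|B|-1}$. Therefore the \emph{monomials}
\begin{equation}\label{eq:monomial}
\Delta_\tau\prod_{B\in\tau}K_B^{a_B}\prod_j\kk_{b_j},\qquad a_B\in\Z,\quad b_j\neq 0,-1,
\end{equation}
form a basis of $\hT_n$. Here $K_B$ stands for $K_i$ with any $i\in B$. The monomials with all $a_B\geq0$ and all $b_j>0$ span a subring $T_n$. Their products are computed by~\eqref{eq:diagonal}, so $T_n$ maps onto $R^*(\Cg^n)$. This is the ring that describes the stable cohomology of $\Cg^n$ in~\cite{Loo96}.

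The pullback $\pi_i^*\colon\hT_{n-1}\to\hT_n$ is the ring homomorphism that adds the block $\{i\}$ with exponent $0$. The pushforward $\pi_{i*}$ replaces a block $\{i\}$ with exponent $a$ by a factor $\kk_{a-1}$, and removes $i$ from any larger block. Thus
\[
\pi_{i*}(K_i^a\,\pi_i^*\alpha)=\kk_{a-1}\alpha,\qquad \pi_{i*}(\Delta_{ij}\,\pi_i^*\alpha)=\alpha .
\]
So the projection formula holds. The pushforwards commute with each other, and on $T_n$ all these operations lift the geometric ones.

\subsection{The evaluation}

Recall the multi-index classes
\begin{equation}\label{eq:multi}
\kappa_{b_1,\dots,b_k}=\sum_{\tau}\prod_{B\in\tau}(|B|-1)!\;\kappa_{\sum_{j\in B}b_j},
\end{equation}
where $\tau$ runs over the set partitions of $\{1,\dots,k\}$. Let $\varepsilon\colon R^{g-2}(\M_g)\to\Q$ be the socle evaluation, given by integration against a non-zero multiple of $\lambda_g\lambda_{g-1}$. Faber's intersection number formula~\cite{Fab99,GP98,Giv01,BS11} states that $\varepsilon(\kappa_{b_1,\dots,b_k})$ is equal to $(2g-3+k)!/\prod_j(2b_j+1)!!$, up to a non-zero factor that depends only on $g$. For $n=0$ and $I_0=1$ we have
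\[
\Omega(I)=\sum_{k\geq0}\frac{(-1)^k}{k!}\sum_{b_1,\dots,b_k\geq 1} I_{b_1}\cdots I_{b_k}\,\kappa_{b_1,\dots,b_k}.
\]
Since $(\frac32)_b=2^{-b}(2b+1)!!$, the binomial theorem shows that we can normalize $\varepsilon$ so that
\begin{equation}\label{eq:Faber}
\varepsilon(\Omega(I))=\Res w_0^{2-2g}\,d\xi .
\end{equation}

Let $\nabla_m$, $m\in\Z$, be the commuting derivations given by $\nabla_mw_j=w_{j+m}$. We extend $\varepsilon$ to a linear form on $L_0=\hT_0$, supported in degree $g-2$, by requiring
\begin{equation}\label{eq:extension}
\varepsilon\big(\kk_{m_1}\cdots\kk_{m_k}\,\Omega(I)\big)=(-1)^k\Res\big(\nabla_{m_1}\cdots\nabla_{m_k}w_0^{2-2g}\big)\,d\xi
\end{equation}
for $m_1,\dots,m_k\leq-2$. Equation~\eqref{eq:extension} then holds for all integers $m_j$. Indeed, for $m\geq 0$ the operator $\nabla_m$ is the derivative in the direction $v^mI$, which multiplies $\Omega(I)$ by $-\kk_m$. The operator $\nabla_{-1}$ is $d/d\xi$, whose image has no residue.

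For $\beta\in\hT_n$ put $\int\beta=\varepsilon(\pi_{1*}\cdots\pi_{n*}\beta)$. On $T_n$ this is the socle evaluation of $R^*(\Cg^n)$. Define
\[
E_n=\prod_{j=1}^n\Big(K_j+\sum_{i<j}\Delta_{ij}\Big)=\sum_\tau\Delta_\tau\prod_{B\in\tau}(|B|-1)!\,K_B .
\]
For the word~\eqref{eq:word}, let $[\mu]=K_1^{a_1}\cdots K_n^{a_n}\,\kappa_{b_1,\dots,b_k}\in L_n$.

\begin{lemma}\label{lem:dictionary}
For every word $\mu$ we have
\[
\int E_n\,[\mu]\,\Omega(I;J)=(2g-2)_{n+k}\,\Res\mu\,d\xi .
\]
The elements $[\mu]$, for $\mu$ reduced and $\|\mu\|\leq s$, form a basis of the space of elements of $L_n$ of size at most $s$.
\end{lemma}

\begin{proof}
For a Laurent series $f=\sum f_mv^m$ write $\kk(f)=\sum f_m\kk_m$. If $f$ has nilpotent coefficients, equation~\eqref{eq:extension} gives
\begin{equation}\label{eq:exp}
\varepsilon\big(e^{-\kk(f)}\,\Omega(I)\big)=\Res\big((e^fI)^{[0]}\big)^{2-2g}\,d\xi .
\end{equation}
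Take variables $z_1,\dots,z_{n+k}$ with square zero. Put $\phi_i=v^{a_i}J_i/I$ and $Z=\sum_jz_{n+j}v^{b_j}$. By~\eqref{eq:AC} and~\eqref{eq:multi}, the class $[\mu]\,\Omega(I;J)$ is the coefficient of $z_{n+1}\cdots z_{n+k}$ in
\[
\Omega(I)\,e^{-\kk(\log(1-Z))}\prod_{i=1}^n\frac{\phi_i}{1-Z}(K_i).
\]
By the second formula for $E_n$, the pushforward of $E_n\prod_if_i(K_i)$ to $\hT_0$ is the coefficient of $z_1\cdots z_n$ in $e^{-\kk(\log(1-\sum z_if_i))}$. So our integral is the coefficient of $z_1\cdots z_{n+k}$ in~\eqref{eq:exp}, taken with $e^f=1-Z-\sum z_i\phi_i$. For this $f$,
\[
(e^fI)^{[0]}=w_0-\sum_iz_iw_{i,a_i}-\sum_jz_{n+j}w_{b_j},
\]
and the first statement follows.

If $\mu$ is reduced, then $[\mu]$ is the sum of $\prod K_i^{a_i}\prod\kk_{b_j}$ and of monomials that have size at most $\|\mu\|$ and fewer factors $\kk$. This gives the second statement.
\end{proof}

\subsection{Classes attached to the open strata}\label{subsec:strata}

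If $j$ is the second smallest element of a block of $\sigma$, the $j$-th factor of $E_n$ vanishes in $L_\sigma$. So the only non-zero component of $E_n$ is $K_1\cdots K_n$, at the partition into singletons. In particular $E_n$ is symmetric. Since $E_n/K_1\in T_n$, we get $E_n/K_i\in T_n$ for all $i$.

Pullback to the diagonal $\Delta_{jk}$ lifts to the projection $\hT_n\to\hT_{n-1}$ onto the components in which $j$ and $k$ share a block. Hence $E_n/K_i$ restricts to zero on every diagonal. By the excision sequence, multiplication by $E_n/K_i$ is a well-defined map $R^*(\M_{g,n})\to R^*(\Cg^n)$. This is a version of the familiar use of $\psi$-classes to discard rational tails, as in~\cite[section 5]{KLLS}. We obtain linear forms
\[
\varepsilon_i\colon R^{g-1}(\M_{g,n})\to\Q,\qquad \varepsilon_i(\alpha)=\int\alpha\,E_n/K_i,\qquad i=1,\dots,n.
\]

For a partition $\sigma$ with $k$ blocks and $\alpha\in L_\sigma$, let $\iota_\sigma(\alpha)=\Delta_\sigma E_k\,\alpha\in\hT_n$, where $E_k\alpha$ is written using one point from each block. The only non-zero component of $\iota_\sigma(\alpha)$ is in $L_\sigma$. Therefore
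\begin{equation}\label{eq:component}
\int\beta\,\iota_\sigma(\alpha)=\int E_k\,\beta_\sigma\,\alpha\qquad\text{for all }\beta\in\hT_n .
\end{equation}
For each block $B$, the map $\alpha\mapsto\iota_\sigma(\alpha)/K_B$ descends to a map $R^*(\M_{g,k})\to R^*(\Cg^n)$, which raises the degree by $n-1$.

Let $\fa_n\subset T_n$ be the span of those monomials of $T_n$ that have all $a_B\geq1$. For $\alpha\in S_{g,k}$, the class $\iota_\sigma(\alpha)$ is the sum of $\Delta_\sigma\,\alpha\prod_BK_B$ and of monomials in $\fa_n$ with coarser partitions. Hence
\begin{equation}\label{eq:ideal}
\fa_n=\bigoplus_\sigma\iota_\sigma(S_{g,|\sigma|}).
\end{equation}

\begin{lemma}\label{lem:unique}
Let $\beta\in\hT_n$ have degree $e$, and suppose that all its components have size at most $s$, where $2s\leq g-2-e$. If $\int\beta\alpha=0$ for all $\alpha\in\fa_n$, then $\beta=0$.
\end{lemma}

\begin{proof}
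Write $\beta_\sigma$ as a linear combination of the $[\mu]$ for reduced words of weight $e$ and size at most $s$. By~\eqref{eq:component} and lemma~\ref{lem:dictionary}, we get a linear relation among the $[\xi^{g-2-e}]\bar\mu$ with the same coefficients, up to non-zero factors. It is trivial by proposition~\ref{prop:nondeg}.
\end{proof}

\section{The dual of \texorpdfstring{$R^{>2g/3}(\mathcal{M}_{g,n})$}{the high tautological groups}}\label{sec:open}

In this section we fix $n\geq1$ and $d>2g/3$. Call a reduced word \emph{elementary} if $|\mu|=g-2-d$ and $q(\mu)\leq1$. Thus all $b_j$ are positive, and all $a_i$ are non-negative, except that one of them may be $-1$. An elementary word has size at most $g-d$.

\begin{theorem}\label{thm:open}
For a linear form on $S^d_{g,n}$ the following are equivalent:
\begin{enumerate}
\item it annihilates the $3$-spin relations;
\item it is a linear combination of the $\Res\mu\,d\xi$ for elementary words $\mu$;
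\item it is of the form $\alpha\mapsto\sum_i\varepsilon_i(\beta_i\alpha)$ with $\beta_i\in R^{g-1-d}(\M_{g,n})$;
\item it factors through $R^d(\M_{g,n})$.
\end{enumerate}
\end{theorem}

The main point is that (1) implies (2). We first drop the requirement of homogeneity, and determine the space $\mathcal S$ of all $d$-admissible elements of $\mathcal F^0\oplus\dots\oplus\mathcal F^d$. Then we find the elements of $\mathcal S$ that lie in $\mathcal F^d$.

\subsection{An upper bound}

Let
\[
\mathcal G=\bigoplus_{\mu\text{ reduced}}\big\{\text{polynomials in $y$ of type }g-d-\|\mu\|\big\}.
\]
Only words of size at most $g-d$ contribute, so $\mathcal G$ is finite-dimensional.

\begin{lemma}\label{lem:upper}
We have $\dim\mathcal S\leq\dim\mathcal G$.
\end{lemma}

\begin{proof}
By lemma~\ref{lem:trig}, there are series $\sR_m$ of order exactly $m$ in $v$ such that $\sR_m-\sC_{j(m)}$ is a linear combination of the $\sC_{j(m')}$ with $m'<m$. We have $\sR_0=\sA$ and $\sR_1=\sB-\sA$. Write $I=\sum p_m\sR_m$ and $J_i=\sum p_{i,m}\sR_m$.

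Let $\nu$ run over the monomials that contain exactly one factor $p_{i,m}$ for each $i$, and some number $k(\nu)$ of factors $p_m$ with $m\geq2$. Summing over the factors of $\nu$, put
\[
\operatorname{ind}\nu=\sum m,\qquad \operatorname{ch}\nu=\sum\lfloor 3m/2\rfloor,\qquad \|\nu\|=\sum\lceil m/2\rceil=2\operatorname{ind}\nu-\operatorname{ch}\nu .
\]
Since $I_m$ is a linear combination of $p_0,\dots,p_m$, and similarly for $J_{i,m}$, each $F\in\mathcal S$ has the form
\[
F=\sum_\nu\nu\cdot p_0^{-\chi-k(\nu)}f_\nu(p_1/p_0),\qquad \deg f_\nu\leq d-\operatorname{ind}\nu .
\]
Filter $\mathcal S$ by the least value of $\operatorname{ind}\nu$ with $f_\nu\neq0$, and consider a monomial $\nu$ that attains this value.

Put $t=c_1$. Under~\eqref{eq:subst} we have
\[
p_0=1+t+\cdots,\qquad p_1=t+\cdots,\qquad p_m=c_{j(m)}+\cdots,\qquad p_{i,m}=c_{i,j(m)}+\cdots,
\]
where the dots are linear in variables with larger indices than the ones displayed. So the monomial in the variables $c_{j(m)}$, $c_{i,j(m)}$ that corresponds to $\nu$ has the coefficient
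\[
(1+t)^{-M}f_\nu\big(t/(1+t)\big),\qquad M=\chi+k(\nu)>0.
\]
Now
\[
[t^a]\,\frac{t^b}{(1+t)^{M+b}}=(-1)^{a-b}\,\frac{(M)_a}{a!}\cdot\frac{a(a-1)\cdots(a-b+1)}{(M)_b}.
\]
Hence the coefficient of $t^a$ is $(-1)^a(M)_a/a!$ times a polynomial in $a$, which has degree at most $d-\operatorname{ind}\nu$ and determines $f_\nu$. Admissibility says that this polynomial vanishes at all $a\geq 0$ for which $a+\operatorname{ch}\nu$ is in the list~\eqref{eq:charges}. There are at least $\lfloor(3d-g-1-\operatorname{ch}\nu)/2\rfloor+1$ such values. The remaining dimension is zero or at most
\[
d-\operatorname{ind}\nu-\Big\lfloor\frac{3d-g-1-\operatorname{ch}\nu}{2}\Big\rfloor=\Big\lceil\frac{g-d-\|\nu\|+1}{2}\Big\rceil .
\]
So it is bounded by the dimension of the space of polynomials of type $g-d-\|\nu\|$.

Finally, replace the indices $m=0,1,2,3,4,\dots$ by $0,-1,1,-2,2,\dots$. This is a size-preserving bijection between the monomials $\nu$ and the reduced words.
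\end{proof}

\subsection{Construction of solutions}

Put
\[
U_m=\frac{w_m}{\sin\theta}\quad(m\geq0),\qquad U_{-m}=\Big(\frac{d}{dy}\Big)^mU_0\quad(m>0),
\]
and define $U_{i,m}$ in the same way from $J_i$. These are power series in $1-y$. For a word $\mu$, let $U^\mu$ be the result of replacing each letter $w$ by $U$. For $\mu$ reduced and $\gamma$ of type $g-d-\|\mu\|$, define
\[
\omega(\mu,\gamma)=\frac{\gamma(y)\,U^\mu\,dy}{(1-y^2)^{d+1+|\mu|}},\qquad \Phi(\mu,\gamma)=\Res_{y=1}\omega(\mu,\gamma).
\]
We extend $\omega$ and $\Phi$ linearly to $\mathcal G$.

\begin{lemma}\label{lem:construction}
We have $\Phi(\mathcal G)\subset\mathcal S$.
\end{lemma}

\begin{proof}
The coefficient of $I_k$ in $U_m$ has order at least $k+m$ at $y=1$, and similarly for $U_{i,m}$. So the part of $U^\mu$ of degree $d'$ has order at least $d'+|\mu|$. It contributes to the residue only if $d'\leq d$.

Now make the substitution~\eqref{eq:subst} and take the coefficient of a monomial of charge $c$. By lemma~\ref{lem:trig}, the series $\sC_j$ contributes to $U_m$ and $U_{i,m}$ a polynomial of type $j+|m|+2m$, for both signs of $m$. Moreover, $U_0$ is a non-zero constant when all $c_j$ vanish. So the coefficient in $U^\mu$ is a polynomial of type $c+\|\mu\|+2|\mu|$.

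The coefficient in $\omega(\mu,\gamma)$ is therefore $r(y)\,dy$, where $r$ is a rational function whose finite poles are at $y=\pm1$. The degree of $r$ is at most $c+g-3d-2$, and $r$ has the parity of this number. For $c$ in the list~\eqref{eq:charges}, the function $r$ is odd and of degree at most $-3$. So the residues of $r(y)\,dy$ at $1$ and $-1$ are equal, and their sum is zero.
\end{proof}

For an elementary word $\mu$, the form $\mu\,d\xi$ belongs to $\omega(\mathcal G)$. Indeed, if $q(\mu)=0$, it is $\omega(\mu,\xi_y)$. If $a_i=-1$, let $\mu'$ be the word obtained by changing $a_i$ to $0$. Then $w_{i,-1}\,d\xi=d(U_{i,0}\sin\theta)$ gives
\[
\mu\,d\xi=\omega(\mu,1)-\omega(\mu',y).
\]

\subsection{The homogeneous solutions}

The next argument is a zero estimate of the kind used in transcendence theory: a rational function of small degree that is constant to high order must be constant.

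\begin{lemma}\label{lem:top}
Let $(\gamma_\mu)\in\mathcal G$ be non-zero, and suppose that its image $F$ under $\Phi$ lies in $\mathcal F^d$. Then $F\neq0$. Every word $\mu$ of maximal size with $\gamma_\mu\neq0$ is elementary, and $\gamma_\mu$ is a constant multiple of $\xi_y^{1-q(\mu)}$.
\end{lemma}

\begin{proof}
Let $s\leq g-d$ be the maximal size. Note that $d-2s\geq3d-2g\geq1$. For $m>0$, the function $U_{-m}$ is the sum of $\xi_y^m\,w_{-m}/\sin\theta$ and of terms that involve $w_0,w_{-1},\dots,w_{1-m}$. So we can write
\[
\sum_\mu\omega(\mu,\gamma_\mu)=\sum_\mu h_\mu\,\bar\mu\,\frac{d\xi}{\xi^{d+1}},
\]
where the $h_\mu$ are Laurent series in $\xi$. The words on the right have size at most $s$, and those of size $s$ are reduced. Fix one of size $s$ with $\gamma_\mu\neq0$, and put $q=q(\mu)$ and $a=g-2-d-|\mu|$. Its coefficient is
\[
h_\mu=\gamma_\mu\Big(\frac{1-y^2}{\xi}\Big)^a\xi_y^{q-1}=\mathrm{const}\cdot\gamma_\mu\,(1+y)^a(2y+1)^{q-1-2a}(2y-1)^{q-1}.
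\]

The component of $F$ in $\mathcal F^{d-j}$ is the sum of $[\xi^j]h_{\mu'}\cdot[\xi^{d-j}]\bar\mu'$ over all words $\mu'$. It vanishes for $j\geq1$. By the two parts of proposition~\ref{prop:nondeg}, we get $[\xi^j]h_\mu=0$ for $1\leq j\leq d-2s$. If $F=0$, we also get $h_\mu=0$ at $y=1$.

We claim that $h_\mu$ is constant. We have
\[
\frac{dh_\mu}{dy}=N(y)\,(1+y)^{a-1}(2y+1)^{q-2-2a}(2y-1)^{q-2}
\]
for a polynomial $N$ that vanishes to order at least $d-2s$ at $y=1$. Since $a-2q+2=g-d-s\geq\deg\gamma_\mu$, the function $h_\mu$ is finite at $y=\infty$. So its derivative is $O(y^{-2})$, which gives $\deg N\leq g-d-s+1$. The difference of the two bounds is
\[
(d-2s)-(g-d-s+1)=(3d-2g-1)+(g-d-s)\geq0 .
\]
If it is positive, then $N=0$. If it is zero, then $s=g-d$, so $\gamma_\mu$ is constant and $a=2q-2$. In this case the logarithmic derivative of $h_\mu$ at $y=1$ is
\[
\frac a2+\frac23(q-1-2a)+2(q-1)=q-1 .
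\]
It must vanish, so $q=1$ and $a=0$. This proves the claim.

The constant $h_\mu$ is non-zero, so $F\neq0$. Furthermore, $\gamma_\mu$ is proportional to $(1+y)^{-a}(2y+1)^{2a+1-q}(2y-1)^{1-q}$. It is even or odd, so its orders at $y=1$ and $y=-1$ agree, and $a=0$. It is a polynomial, so $q\leq1$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:open}]
By lemma~\ref{lem:top} the map $\Phi$ is injective. By lemmata~\ref{lem:upper} and~\ref{lem:construction} it is then an isomorphism $\mathcal G\to\mathcal S$. So a form satisfying (1) is the image of some $(\gamma_\mu)\in\mathcal G$. By lemma~\ref{lem:top}, we can remove all words of maximal size by subtracting multiples of $\Res\mu\,d\xi$ for elementary $\mu$. Induction on the size gives (2).

For an elementary word $\mu$ there is an $i$ with $K_i[\mu]\in S_{g,n}$. By lemma~\ref{lem:dictionary}, the form $\Res\mu\,d\xi$ is proportional to $\alpha\mapsto\varepsilon_i(K_i[\mu]\alpha)$. So (2) implies (3). Clearly (3) implies (4), and (4) implies (1) by theorem~\ref{thm:PPZ}.
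\end{proof}

\begin{remark}\label{rem:dimension}
The residues of the elementary words are independent by proposition~\ref{prop:nondeg}. So, for $d>2g/3$, the estimate of~\cite[section 6]{KLLS} can be replaced by the equality
\[
\dim R^d(\M_{g,n})=\sum_{k\geq0}\binom{n+k-1}{k}p(g-2-d-k)+n\sum_{k\geq0}\binom{n+k-2}{k}p(g-1-d-k),
\]
where $p$ is the partition function and $\binom{k-1}{k}=\delta_{k,0}$.
\end{remark}

\section{Non-degeneracy of the residues}\label{sec:nondeg}

In this section we prove proposition~\ref{prop:nondeg}. Put
\[
u_m=\xi^{-m-1/2}w_m=\sum_{k\geq0}\frac{I_k\,\xi^k}{(\frac32)_{k+m}},
\]
and define $u_{i,m}$ in the same way. Then $\bar\mu$ is obtained from $\mu$ by replacing each $w$ by $u$. The operator $\vartheta=\xi\,d/d\xi$ acts by $\vartheta u_m=u_{m-1}-(m+\frac12)u_m$, so it raises the size by at most one. We call the number $k$ in~\eqref{eq:word} the \emph{length} of the word.

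\subsection{Integration by parts}

For $r\neq1$ and any power series $X$ we have
\begin{equation}\label{eq:parts}
[\xi^d]\big(u_0^{-r}\,(\vartheta u_0)\,X\big)=\frac1{1-r}\,[\xi^d]\big(u_0^{1-r}\,(d-\vartheta)X\big).
\end{equation}
Suppose that $\bar\mu$ contains the factor $u_{-1}=\vartheta u_0+\frac12u_0$. Then~\eqref{eq:parts}, with $r=\chi+k\geq3$, expresses $[\xi^d]\bar\mu$ through words of smaller length and of size at most $\|\mu\|$. Induction on the length proves the first part of the proposition.

\subsection{A triangular system of generators}

Order the variables as
\[
u_0,\quad u_{-1},\quad u_1,\quad u_{-2},\quad u_2,\quad\dots,
\]
and number the positions from $0$. The variable in position $j$ has size $\lceil j/2\rceil$. The indices in positions $0,\dots,j$ are consecutive integers, the largest being $\lfloor j/2\rfloor$. So the linear combinations of these $j+1$ variables are exactly the series
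\[
\sum_{k\geq0}\frac{f(k)\,I_k\,\xi^k}{(\frac32)_{k+\lfloor j/2\rfloor}},\qquad f\in\Q[k],\quad\deg f\leq j .
\]
Let $V_j$ be the one with $f(k)=k(k-1)\cdots(k-j+1)$. It does not involve $I_0,\dots,I_{j-1}$, and it does involve $I_j$. Hence $V_0,\dots,V_j$ form another basis of the same space. Note that $V_0=u_0$ and $V_1=\vartheta u_0$. Define $V_{i,j}$ in the same way from $J_i$.

The span of the $\bar\mu$ with $\|\mu\|\leq s$ is therefore also spanned by the products
\begin{equation}\label{eq:Vword}
V_0^{-\chi-k}\prod_{i=1}^nV_{i,m_i}\prod_{j=1}^kV_{l_j},\qquad l_j\geq1,\quad \sum\lceil m_i/2\rceil+\sum\lceil l_j/2\rceil\leq s .
\end{equation}
The number of such products with all $l_j\geq2$ is equal to the number of reduced words of size at most $s$. By the first part of the proposition, it is enough to show that the coefficients of $\xi^d$ in these products are linearly independent.

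\subsection{Proof of non-degeneracy}

Put $I_0=1$ and $I_1=t$. Filter the polynomials in the remaining variables $I_m$, $m\geq2$, and $J_{i,m}$, $m\geq0$, by their degree, treating $t$ as a scalar. Take a product~\eqref{eq:Vword} with all $l_j\geq2$, and let $h=\sum m_i+\sum l_j$. Its coefficient of $\xi^d$ has no terms of degree less than $h$. The part of degree $h$ is a non-zero multiple of
\[
\prod_{i}J_{i,m_i}\prod_jI_{l_j}\cdot[\xi^{d-h}]\big(1+\tfrac23t\xi\big)^{-\chi-k}.
\]
The last factor is non-zero, because $h\leq2s\leq d$. Different products give different monomials here, so there is no linear relation among them. This proves proposition~\ref{prop:nondeg}.

\section{The socle pairing on \texorpdfstring{$\mathcal{C}_g^n$ and $\mathcal{M}^{\mathrm{rt}}_{g,n}$}{fibre powers and rational tails}}\label{sec:pairing}

In this section we prove our main result.

\begin{theorem}\label{thm:main}
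Let $n\geq0$ and $e\leq g/3-2$. For $X=\Cg^n$ and for $X=\Mrt_{g,n}$, the socle pairing
\[
R^e(X)\times R^{g-2+n-e}(X)\longrightarrow\Q
\]
is perfect. For $X=\Cg^n$, the monomials~\eqref{eq:monomial} of degree $e$ that lie in $T_n$ form a basis of $R^e(X)$.
\end{theorem}

Negative values of $e$ are allowed, in which case the theorem says that both groups vanish.

\subsection{Fibre powers}

The components of an element of $T_n^e$ have size $e$. By lemma~\ref{lem:unique}, the pairing embeds $T^e_n$ in the dual of $R^{g-2+n-e}(\Cg^n)$. So for $X=\Cg^n$ the theorem is a consequence of the following proposition.

\begin{proposition}\label{prop:represent}
Let $e\leq g/3-2$. Every linear form $\ell$ on $R^{g-2+n-e}(\Cg^n)$ is of the form $\alpha\mapsto\int\beta\alpha$ for some $\beta\in T^e_n$.
\end{proposition}

\begin{proof}
We use induction on $n$, for all $e$ at once. Note that theorem~\ref{thm:open} applies in degree $g-1-e$.

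Let $n=0$, and let $\pi\colon\M_{g,1}\to\M_g$ be the projection. By theorem~\ref{thm:open}, the form $\ell\circ\pi_*$ on $R^{g-1-e}(\M_{g,1})$ is the pairing with some $\beta'\in T_1^e$. Then $\beta=\pi_*(K_1\beta')/(2g-2)$ represents $\ell$.

For $n\geq1$ we proceed in three steps.

\smallskip
\emph{Step 1: a representing class with possible poles.} Let $\sigma$ be a partition with $k$ blocks, and let $B$ be one of them. The map $\alpha\mapsto\ell(\iota_\sigma(\alpha)/K_B)$ is a linear form on $R^{g-1-e}(\M_{g,k})$. By theorem~\ref{thm:open} and lemma~\ref{lem:dictionary}, there is a $\beta_{\sigma,B}\in L_\sigma$ of degree $e$ such that
\begin{equation}\label{eq:step1}
\ell\big(\iota_\sigma(\alpha)/K_B\big)=\int E_k\,\beta_{\sigma,B}\,\alpha/K_B\qquad\text{for all }\alpha\in S^{g-1-e}_{g,k},
\end{equation}
and such that $\beta_{\sigma,B}/K_B$ is a linear combination of the $[\mu]$ for elementary words. Thus $\beta_{\sigma,B}$ has size at most $e+2$. It contains no $\kk_m$ with $m<0$ and no negative power of $K_B$.

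Replace $\alpha$ by $K_B\alpha$ in~\eqref{eq:step1}. We see that, for every $B$, the class $\beta_{\sigma,B}$ represents the same form $\ell\circ\iota_\sigma$. Since $2(e+2)\leq g-2-e$, lemma~\ref{lem:unique} shows that $\beta_\sigma\coloneqq\beta_{\sigma,B}$ does not depend on $B$. In particular it contains no negative powers at all, that is, $\beta_\sigma\in S_{g,k}$.

Let $\beta\in\hT_n$ be the element with components $\beta_\sigma$. By~\eqref{eq:component}, \eqref{eq:ideal}, and~\eqref{eq:step1},
\begin{equation}\label{eq:agree}
\ell(\alpha)=\int\beta\alpha\qquad\text{for all }\alpha\in K_i^{-1}\fa_n\text{ of degree }g-2+n-e,\quad i=1,\dots,n.
\end{equation}
The space $K_i^{-1}\fa_n$ is spanned by the monomials of $T_n$ in which every block that does not contain $i$ has a positive exponent.

\smallskip
\emph{Step 2: the class $\beta$ lies in $T_n$.} The component of the monomial~\eqref{eq:monomial} in $L_\tau$ contains $K_B$ with exponent $a_B+|B|-1$. In the components at coarser partitions these exponents are added. All components of $\beta$ are polynomial. By induction from finer to coarser partitions, it follows that every monomial of $\beta$ has $a_B+|B|-1\geq0$ for all $B$, and $b_j>0$ for all $j$.

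The pushforward $\pi_{i*}$ either lowers one of the numbers $a_B+|B|-1$ by one, or replaces a block $\{i\}$ by some $\kk_m$ with $m\geq-1$. Hence $\pi_{i*}\beta$ has degree $e-1$, and its components have size at most $e+1$.

By the induction hypothesis, the form $\ell\circ\pi_i^*$ is represented by some $\beta_i\in T^{e-1}_{n-1}$. We have $\pi_i^*\fa_{n-1}\subset K_i^{-1}\fa_n$. So~\eqref{eq:agree} and the projection formula show that $\pi_{i*}\beta-\beta_i$ pairs to zero with $\fa_{n-1}$. By lemma~\ref{lem:unique}, we get $\pi_{i*}\beta=\beta_i\in T_{n-1}$. Consequently, the pushforward of $\beta$ along any non-empty set of points contains no $\kk_m$ with $m\leq-2$.

Suppose that some monomial of $\beta$ has a block with negative exponent. Among all such blocks of all monomials, choose $B$ minimal for inclusion, and let $a<0$ be an exponent with which it occurs. Push $\beta$ forward along the points of $B$. A factor $\kk_{a-1}$ can only come from a block with exponent $a$ that is contained in $B$, and by minimality this block is $B$ itself. The monomials of $\beta$ that contain $B$ with exponent $a$ have distinct pushforwards. So $\kk_{a-1}$ occurs in the result, which is a contradiction. Therefore $\beta\in T_n$.

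\smallskip
\emph{Step 3: the class $\beta$ represents $\ell$.} By step 2, the difference $\ell'(\alpha)=\ell(\alpha)-\int\beta\alpha$ is a linear form on $R^{g-2+n-e}(\Cg^n)$. It vanishes on all the spaces $K_i^{-1}\fa_n$, and in particular on $\fa_n$.

A monomial of $T_n$ outside $\fa_n$ has a block $B$ with exponent $0$. We write it as $\Delta_B\alpha$, where $\Delta_B$ is the diagonal of $B$ and $\alpha$ is pulled back from the other $n-|B|$ points. The map $\alpha\mapsto\ell'(\Delta_B\alpha)$ is a linear form on the tautological group of $\Cg^{n-|B|}$ that lies $e-1$ degrees below the socle. By the induction hypothesis it is represented by an element of $T^{e-1}_{n-|B|}$. It vanishes on $\fa_{n-|B|}$, because $\Delta_B\,\fa_{n-|B|}\subset K_i^{-1}\fa_n$ for $i\in B$. By lemma~\ref{lem:unique} it is zero. Hence $\ell'=0$.
\end{proof}

\subsection{Rational tails}

Petersen~\cite{Pet16}, generalizing an argument of Tavakol~\cite{Tav14}, showed that Poincar\'e duality passes from $R^*(\Cg^n)$ to $R^*(\Mrt_{g,n})$. We need his blow-up argument in a range of degrees, and we give it in the language of Hassett's spaces~\cite{Has03}.

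For a weight vector $a\in(0,1]^n$, let $Y_a$ be the preimage of $\M_g$ in the moduli space $\oM_{g,a}$ of weighted stable curves. It is $\Cg^n$ for small weights and $\Mrt_{g,n}$ for $a=(1,\dots,1)$. Let $R^*(Y_a)$ be the subring of the Chow ring generated by the $\kk_m$, the cotangent classes, the diagonals, and the boundary divisors. In the two extreme cases this is the usual tautological ring. The pairing is defined by pushing forward to $\M_g$ and integrating against $\lambda_g\lambda_{g-1}$.

\begin{proof}[End of the proof of theorem~\ref{thm:main}]
We show that the pairing between $R^e(Y_a)$ and $R^{N-e}(Y_a)$, where $N=g-2+n$, is perfect for all $a$ and all $e\leq g/3-2$. We use induction on $n$. For fixed $n$ we start from small weights and increase them, crossing one wall $\sum_{i\in B}a_i=1$ at a time.

At such a wall the space $Y$ is replaced by its blow-up $Y'$ along the locus $Z$ where the points of $B$ coincide~\cite{Has03}. The locus $Z$ has codimension $c=|B|-1$, and it is a space of the same kind with $n-c$ points. Its class is a product of diagonals, and its normal bundle is the sum of $c$ copies of the tangent line at the merged point. The generators of $R^*(Y)$ restrict to generators of $R^*(Z)$, up to sign, or to zero, and all generators of $R^*(Z)$ arise in this way. The generators of $R^*(Y')$ differ from pullbacks by multiples of the exceptional divisor $D$. So the blow-up formula for Chow groups gives
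\[
R^k(Y')=R^k(Y)\oplus\bigoplus_{j=1}^{c-1}R^{k-j}(Z)\,D^j .
\]

The first summand is orthogonal to the others. The pairing of $zD^j$ with $z'D^{j'}$ is zero if $j+j'<c$, and it is the pairing of $z$ with $z'$ on $Z$, up to sign, if $j+j'=c$. Hence the pairing between $R^e(Y')$ and $R^{N-e}(Y')$ is block triangular. Its diagonal blocks are the pairings
\[
R^e(Y)\times R^{N-e}(Y)\to\Q,\qquad R^{e-j}(Z)\times R^{(N-c)-(e-j)}(Z)\to\Q ,
\]
which are perfect by induction.
\end{proof}

\section{Relations among the even \texorpdfstring{$\kappa$}{kappa}-classes}\label{sec:even}

In this section we prove an independence statement that holds in exactly the degrees not covered by theorem~\ref{thm:open}.

\begin{theorem}\label{thm:even}
Let $n\geq1$ and $d\leq2g/3$. Let $s_1<s_2<\cdots$ be positive integers with $s_r\geq2r-1$ for all $r$. Then the classes $\kappa_{b_1,\dots,b_k}$ of degree $d$, with $b_1\leq\dots\leq b_k$ taken from the sequence $(s_r)$, are linearly independent in $R^d(\M_{g,n})$. More precisely, for any non-trivial linear combination $\alpha$ of them there is a $\beta\in R^{g-1-d}(\M_{g,n})$ with $\varepsilon_1(\alpha\beta)\neq0$.
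\end{theorem}

We need a bound on an order of vanishing. Put $I_0=1$ and
\[
z_b=\Big(\sum_{k\geq0}\frac{I_k}{(\frac32)_{k+b}}\Big)\Big/\Big(\sum_{k\geq0}\frac{I_k}{(\frac32)_{k}}\Big)\in\Q[[I_1,I_2,\dots]].
\]
The \emph{order} of such a series is the least degree of its monomials, where $\deg I_k=k$.

\begin{lemma}\label{lem:order}
Let $P(x_1,\dots,x_R)$ be a non-zero polynomial that is homogeneous of degree $d\geq1$ for $\deg x_r=s_r$. Then $P(z_{s_1},\dots,z_{s_R})$ has order at most $(d-1)/2$.
\end{lemma}

\begin{proof}
Introduce a variable $\tau$ of degree $0$ and put $Z_r=e^{s_r\tau}z_{s_r}$. Then $P(Z)=e^{d\tau}P(z)$, which has the same order as $P(z)$.

We claim that for each $r$ the Jacobian of $Z_1,\dots,Z_r$ with respect to $\tau,I_1,\dots,I_{r-1}$ is non-zero at the origin. The logarithmic derivatives of $e^{b\tau}z_b$ at the origin are
\[
b\qquad\text{and}\qquad\frac1{(b+\frac32)_k}-\frac1{(\frac32)_k},\quad k=1,\dots,r-1 .
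\]
They are linearly independent functions of $b$. Any linear combination of them has the form $f(b)/(b+\frac32)_{r-1}$, with $\deg f\leq r$ and $f(0)=0$. If it vanishes at $s_1,\dots,s_r$, then $f=0$. This proves the claim.

So there are vector fields $X_r$, which are combinations of $\partial_\tau,\partial_{I_1},\dots,\partial_{I_{r-1}}$ with power series coefficients, such that $X_rZ_r=1$ and $X_rZ_{r'}=0$ for $r'<r$. The field $X_r$ lowers the order by at most $r-1$. On polynomials in $Z_1,\dots,Z_r$ it acts as $\partial/\partial Z_r$.

Let $x_1^{m_1}\cdots x_R^{m_R}$ be the monomial of $P$ for which $(m_R,\dots,m_1)$ is lexicographically largest. Then $X_1^{m_1}\cdots X_R^{m_R}P(Z)$ is a non-zero constant. Therefore the order of $P(Z)$ is at most
\[
\sum_rm_r(r-1)\leq\sum_rm_r\,\frac{s_r-1}{2}\leq\frac{d-1}{2}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:even}]
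Suppose that $\varepsilon_1(\alpha\beta)=0$ for all $\beta$. By lemma~\ref{lem:dictionary} there is a non-zero polynomial $P$, homogeneous of degree $d$, such that
\[
0=\varepsilon_1\big(\alpha\,\Omega(I;J)\big)=\Res\Big(w_{1,-1}\,w_0^{-\chi}\prod_{i=2}^nw_{i,0}\cdot P\Big(\frac{w_{s_1}}{w_0},\dots,\frac{w_{s_R}}{w_0}\Big)\Big)d\xi .
\]
Take $J_2=\dots=J_n=1$. As $J_1$ varies, the factor in front of $P$ runs over all of $\xi^{-g}\Q[[\xi]]$. Hence $P(w_{s_1}/w_0,\dots,w_{s_R}/w_0)=O(\xi^g)$ for all $I$.

The ratio $w_b/w_0$ is obtained from $\xi^bz_b$ by replacing $I_k$ by $\xi^kI_k$. So $P(z_{s_1},\dots,z_{s_R})$ has order at least $g-d$. This is impossible for $d=0$. For $d\geq1$ it contradicts lemma~\ref{lem:order}, since $g-d\geq d/2$.
\end{proof}

\begin{corollary}\label{cor:even}
Let $n\geq1$, and let $\alpha$ be a polynomial in $\kappa_2,\kappa_4,\kappa_6,\dots$, homogeneous of any degree $d$. The following are equivalent:
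\begin{enumerate}
\item $\alpha$ is a $3$-spin relation;
\item $\alpha=0$ in $R^d(\M_{g,n})$;
\item $\alpha\beta=0$ for all $\beta\in R^{g-1-d}(\M_{g,n})$.
\end{enumerate}
If $d\leq2g/3$, they hold only for the zero polynomial.
\end{corollary}

\begin{proof}
By~\eqref{eq:multi}, the multi-index classes with even indices form a basis of $\Q[\kappa_2,\kappa_4,\dots]$. For $d\leq2g/3$ we apply theorem~\ref{thm:even} with $s_r=2r$. For $d>2g/3$ we apply theorem~\ref{thm:open}.
\end{proof}

\begin{remark}
The constant $2/3$ in the last statement is optimal. For even $d$ there are $p(d/2)$ monomials of degree $d$ in the even $\kappa$-classes. By remark~\ref{rem:dimension}, for fixed $n$ and $d>2g/3$ the dimension of $R^d(\M_{g,n})$ is at most $p(g-d)$ times a polynomial in $g$. So, for any $\delta>0$ and all sufficiently large $g$, these monomials satisfy a relation in every even degree $d\geq(2/3+\delta)g$.
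\end{remark}

\begin{thebibliography}{CKPPPS26}

\bibitem[BS11]{BS11}
A.~Buryak and S.~Shadrin, \emph{A new proof of Faber's intersection number conjecture}, Adv. Math. \textbf{228} (2011).

\bibitem[BSZ16]{BSZ16}
A.~Buryak, S.~Shadrin, and D.~Zvonkine, \emph{Top tautological group of $\mathcal M_{g,n}$}, J. Eur. Math. Soc. \textbf{18} (2016).

\bibitem[CKPPPS26]{CKPPPS26}
S.~Canning, B.~Kong, R.~Pandharipande, D.~Petersen, A.~Pixton, and J.~Schmitt, \emph{A new tautological relation on $\overline{\mathcal M}_{2,14}$ in cohomology}, arXiv:2611.17536.

\bibitem[CLS26]{CLS26}
S.~Canning, H.~Larson, and J.~Schmitt, \emph{The Gorenstein property and Pixton's conjecture for compact type moduli}, arXiv:2607.02249.

\bibitem[Fab99]{Fab99}
C.~Faber, \emph{A conjectural description of the tautological ring of the moduli space of curves}, in: Moduli of curves and abelian varieties, Aspects Math. E33, Vieweg, 1999.

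\bibitem[GP98]{GP98}
E.~Getzler and R.~Pandharipande, \emph{Virasoro constraints and the Chern classes of the Hodge bundle}, Nuclear Phys. B \textbf{530} (1998).

\bibitem[Giv01]{Giv01}
A.~Givental, \emph{Gromov-Witten invariants and quantization of quadratic Hamiltonians}, Mosc. Math. J. \textbf{1} (2001).

\bibitem[GV05]{GV05}
T.~Graber and R.~Vakil, \emph{Relative virtual localization and vanishing of tautological classes on moduli spaces of curves}, Duke Math. J. \textbf{130} (2005).

\bibitem[Has03]{Has03}
B.~Hassett, \emph{Moduli spaces of weighted pointed stable curves}, Adv. Math. \textbf{173} (2003).

\bibitem[Ion02]{Ion02}
E.-N.~Ionel, \emph{Topological recursive relations in $H^{2g}(\mathcal M_{g,n})$}, Invent. Math. \textbf{148} (2002).

\bibitem[Jan17]{Jan17}
F.~Janda, \emph{Relations on $\overline{M}_{g,n}$ via equivariant Gromov-Witten theory of $\mathbb P^1$}, Algebr. Geom. \textbf{4} (2017).

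\bibitem[KLLS17]{KLLS}
R.~Kramer, F.~Labib, D.~Lewanski, and S.~Shadrin, \emph{The tautological ring of $\mathcal M_{g,n}$ via Pandharipande-Pixton-Zvonkine $r$-spin relations}, arXiv:1703.00681.

\bibitem[Loo95]{Loo95}
E.~Looijenga, \emph{On the tautological ring of $\mathcal M_g$}, Invent. Math. \textbf{121} (1995).

\bibitem[Loo96]{Loo96}
E.~Looijenga, \emph{Stable cohomology of the mapping class group with symplectic coefficients and of the universal Abel-Jacobi map}, J. Algebraic Geom. \textbf{5} (1996).

\bibitem[Mum83]{Mum83}
D.~Mumford, \emph{Towards an enumerative geometry of the moduli space of curves}, in: Arithmetic and geometry, Vol.~II, Progr. Math. 36, Birkh\"auser, 1983.

\bibitem[OAI26]{OAI26}
OpenAI, \emph{A high-arity counterexample to Pixton completeness in Chow}, preprint, September 2026.

\bibitem[Pan02]{Pan02}
R.~Pandharipande, \emph{Three questions in Gromov-Witten theory}, in: Proceedings of the International Congress of Mathematicians, Vol.~II, Beijing, 2002.

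\bibitem[PP13]{PP13}
R.~Pandharipande and A.~Pixton, \emph{Relations in the tautological ring of the moduli space of curves}, arXiv:1301.4561.

\bibitem[PPZ15]{PPZ15}
R.~Pandharipande, A.~Pixton, and D.~Zvonkine, \emph{Relations on $\overline{\mathcal M}_{g,n}$ via $3$-spin structures}, J. Amer. Math. Soc. \textbf{28} (2015).

\bibitem[PPZ19]{PPZ19}
R.~Pandharipande, A.~Pixton, and D.~Zvonkine, \emph{Tautological relations via $r$-spin structures}, J. Algebraic Geom. \textbf{28} (2019).

\bibitem[Pet16]{Pet16}
D.~Petersen, \emph{Poincar\'e duality of wonderful compactifications and tautological rings}, Int. Math. Res. Not. (2016).

\bibitem[PTY21]{PTY21}
D.~Petersen, M.~Tavakol, and Q.~Yin, \emph{Tautological classes with twisted coefficients}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{54} (2021).

\bibitem[Pix12]{Pix12}
A.~Pixton, \emph{Conjectural relations in the tautological ring of $\overline{\mathcal M}_{g,n}$}, arXiv:1207.1918.

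\bibitem[Pix26]{Pix26}
A.~Pixton, \emph{The tautological ring of $\mathcal M_{25}$ is not Gorenstein}, arXiv:2609.15949.

\bibitem[Tav14]{Tav14}
M.~Tavakol, \emph{The tautological ring of the moduli space $M^{rt}_{2,n}$}, Int. Math. Res. Not. (2014).

\end{thebibliography}

\end{document}
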